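# Matrix completion and weighted low-rank approximation are hard to approximate within a polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, unless NP = ZPP, the minimum rank of a completion of an $m\times m$ partial matrix cannot be approximated in polynomial time within a factor $m^c$. Here $c>0$ is an absolute constant and the field is arbitrary. Earlier polynomial-time reductions excluded only constant factors. The same bound holds for the minrank of a graph, the length of a linear index code, and the orthogonality dimension. For weighted low-rank approximation, we show that it is hard to do noticeably better than the zero matrix with rank $m^ck$, even when rank $k$ gives an almost perfect fit. It is also hard to match the best rank-one fit using rank $m^c$. Finally, it is hard to find a positive semidefinite completion of rank $m^c$ when one of rank 3 exists.

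## 1. Introduction

For a real matrix $M$ and weights $W\ge0$, write $\|M\|_W^2=\sum_{ij}W_{ij}M_{ij}^2$. *Weighted low-rank approximation* (WLRA) asks for a matrix $X$ of rank at most $k$ that minimizes $\|M-X\|_W^2$. Binary weights model missing data. The zero-error case is *matrix completion*, which makes sense over any field.

Gillis and Glineur [GG] proved that rank-one WLRA is NP-hard to solve within an inverse-polynomial additive error, both for positive and for binary weights. They asked for stronger inapproximability. We ask whether the problem becomes tractable when the algorithm may use a much larger rank and make a much larger error.

### 1.1 Previous results

Say that a matrix $X$ *respects* a graph $H$ if $X_{ij}=X_{ji}=0$ for every edge $ij$. Let $\mathrm{mr}_{\mathbb F}(H)$ be the least rank of a matrix over $\mathbb F$ that respects $H$ and has no zero on its diagonal. After scaling rows, this is the least rank of a completion of the partial matrix with ones on the diagonal and zeros on the edges.

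This quantity is Haemers' minrank of the complement of $H$. It also equals the optimal length of a scalar linear index code for that complement [BBJK]. The orthogonality dimension of $H$ lies between $\mathrm{mr}_{\mathbb F}(H)$ and the chromatic number $\chi(H)$.

- Peeters [Pe] proved that deciding whether $\mathrm{mr}_{\mathbb F}(H)\le3$ is NP-hard.
- Chawin and Haviv [CH1] proved NP-hardness of the gap $k$ versus $2^{(1-o(1))k/2}$ for large constants $k$. Their result covers minrank over finite fields and orthogonality dimension over finite fields and $\mathbb R$. They asked whether the $m^{1-\varepsilon}$ hardness of the chromatic number extends to these parameters. In [CH2] they treat noisy completion for bounded or positive semidefinite (PSD) matrices.
- Hardt, Meka, Raghavendra and Weitz [HMRW] proved hardness of rank 3 versus any constant rank for bounded-entry completion, assuming hardness of approximate coloring. Fei, Minzer and Wang [FMW] recently proved that assumption. A December 2026 paper [Tw] still records constant factors as the known hardness for minrank.
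- Razenshteyn, Song and Woodruff [RSW] proved hardness of WLRA within some constant factor under an average-case hypothesis. Bhaskara, Ruwanpathirana and Wijewardena [BRW] gave an algorithm with enlarged rank and small additive error, under a condition on the norm of the optimum.
- Under general linear constraints, Guruswami, Ren and Tang [GRT] proved hardness of rank 1 versus $m^{o(1/\log\log m)}$ over $\mathbb F_{2^r}$, assuming NP has no subexponential algorithms. Their result holds even for nonzero matrices in a linear subspace.

Hardness of coloring does not directly give polynomial gaps here. Over a fixed finite field, a matrix of rank $r$ yields in general only a coloring with $2^{O(r)}$ colors.

### 1.2 New results

Call a promise problem **hard** if there is a randomized polynomial-time reduction from 3SAT with two properties. Satisfiable formulas always map to YES instances. Unsatisfiable formulas map to NO instances with probability at least $2/3$. A polynomial-time algorithm for a hard problem gives NP ⊆ coRP, and hence NP = ZPP.

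There is an absolute constant $c>0$ for which the following three theorems hold.

**Theorem 1 (completion).** For every field $\mathbb F$, given a graph $H$ on $m$ vertices and an integer $k$, it is hard to distinguish

- YES: $\chi(H)\le k$;
- NO: $\mathrm{mr}_{\mathbb F}(H)>m^ck$.

In the YES case, the 0/1 matrix that records which vertices have equal colors is a completion of rank at most $k$ over every field. Over $\mathbb R$ it is PSD. The NO case places no restriction on the entries. So minimum-rank completion, minrank, linear index coding and orthogonality dimension are all hard to approximate within $m^c$. Also, WLRA with missing data admits no multiplicative error guarantee, even with output rank $m^ck$, unless NP = ZPP.

For the next theorem, define the fraction of the data explained by rank $j$:
$$\varphi_j(M,W)=1-\inf_{\operatorname{rank}X\le j}\frac{\|M-X\|_W^2}{\|M\|_W^2}.$$

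**Theorem 2 (approximation).** Given $m\times m$ matrices $M,W$ and an integer $k$, it is hard to distinguish

- YES: $\varphi_j\ge(1-m^{-c})\,j/k$ for all $1\le j\le k$;
- NO: $\varphi_j\le m^{-c}\,j/k$ for all $j\ge1$.

This holds in each of two settings:

- (a) positive weights: $M$ is the identity and $W\in\{m^{-2},1\}^{m\times m}$;
- (b) missing data: $M,W\in\{0,1\}^{m\times m}$.

Consequently, unless NP = ZPP, neither of the following can be done in polynomial time in either setting.

1. Given that rank $k$ achieves relative squared error $m^{-c}$, find a matrix of rank at most $m^{c/3}k$ with relative squared error at most $1-m^{-c/3}$. The zero matrix has relative error 1.
2. Find a matrix of rank at most $m^{c/3}$ that explains an $m^{-c/3}$ fraction of what the best **rank-one** matrix explains.

**Theorem 3 (constant versus polynomial rank).** The following problems are hard.

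- (a) Given an affine space of $m\times m$ matrices over any fixed field, distinguish whether it contains a matrix of rank 1 or none of rank at most $m^c$.
- (b) Given a real $m\times m$ partial matrix, distinguish whether it has a PSD completion of rank at most 3 or none of rank at most $m^c$.
- (c) Given a graph on $m$ vertices with squared edge lengths in $\{1,\dots,8\}$, distinguish whether it can be realized in $\mathbb R^3$ or in no Euclidean space of dimension at most $m^c$.

**Scope.** The reductions are randomized. The constant $c$ is small, and we do not reach the factor $m^{1-\varepsilon}$. In Theorem 1, $k$ grows polynomially with $m$. At rank one, Theorem 2 gives a multiplicative gap for the explained part of the data, not for the residual error.

### 1.3 Method

The reduction is a randomized graph product, in the style of Feige and Kilian [FK], applied to disjoint copies of a 3-coloring instance. The new part is the soundness proof, which has two steps.

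First, a low-rank matrix on the full, superpolynomially large product gives a strategy for a repeated two-prover game (Section 4). The provers share one row of the matrix and answer according to its nonzero entries. Rank inequalities show that the second prover has few candidate answers. The underlying block-triangular inequality is familiar from Nisan and Wigderson [NW].

Second, a low-rank matrix on a polynomial-size sample extends to a comparable fraction of the full product (Sections 5 and 6). This is an Occam's razor argument in the sense of [BEHW]. The hypotheses are systems of subspaces or ellipsoids.

## 2. Tools

**Fact A** (PCP theorem; Petrank [Pt]). There is $\varepsilon>0$ for which it is NP-hard to distinguish 3-colorable graphs from *far* graphs. A graph is far if every 3-coloring leaves at least an $\varepsilon$ fraction of its edges monochromatic.

The *$p$-fold game* on a graph is played as follows. Alice receives $p$ independent uniform edges. Bob receives one uniform endpoint of each. Alice returns a proper 3-coloring of each of her edges, and Bob returns a color for each of his vertices. They win if they agree in all $p$ coordinates. They may share randomness but cannot communicate. On a far graph, the 1-fold game has value at most $1-\varepsilon/2$.

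**Fact B** (parallel repetition; Raz [Ra]). There is a rational $\delta\in(0,1]$ such that, for every far graph and every $p$, the $p$-fold game has value at most $2^{-\delta p}$.

**Fact C** (Rónyai, Babai and Ganapathy [RBG]). Over any field, $s$ polynomials of degree at most $d$ in $v$ variables have at most $\binom{sd+v}{v}\le(sd+1)^v$ zero patterns.

**Fact D** (Warren [Wa]; see [PR] for patterns with zeros). For $s\ge v$, any $s$ real polynomials of degree at most $d$ in $v$ variables have at most $(Cds/v)^v$ sign patterns. Here $C$ is an absolute constant.

## 3. The reduction

Let $G_0$ be an instance from Fact A with $n$ vertices. By taking disjoint copies we may assume that $n$ is large. Set
$$p=\lceil\log_2n\rceil,\qquad t=8p,\qquad q=6^t,\qquad N=q^{40},$$
$$\Gamma=2^{\lfloor\delta p/12\rfloor},\qquad k=t^2q,\qquad K=\Gamma k,\qquad K_0=\frac{q\,2^{\delta p/3}}{16p},\qquad L=3nt^2.$$
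Then $N=n^{O(1)}$ and $\Gamma=n^{\Omega(1)}$. For large $n$,
$$K_0\ge4\Gamma K,\qquad 2\Gamma K\le q^2,\qquad 2L\le q,\qquad 2^\Gamma\ge N^{10}.\tag{1}$$
Every instance we construct has dimension $m=N^{O(1)}$. We can therefore fix an absolute $c>0$ such that $m^c\le\Gamma/2$.

Let $G$ be the disjoint union of $t^2$ copies of $G_0$, with edge set $E$. If $G_0$ is far, so is $G$. We use the following terms.

- A *literal* is a pair $(x,a)$ of a vertex of $G$ and a color. There are $L$ literals. Literals $(x,a)$ and $(x,b)$ *conflict* if $a\ne b$.
- An *atom* is an edge together with one of its six proper colorings. It contains two literals.
- $\Omega$ is the set of $t$-tuples of atoms. Two tuples *conflict* if a literal of one conflicts with a literal of the other.
- A tuple of edges or atoms is *spread* if its edges lie in distinct copies of $G_0$. Let $\Omega_0\subseteq\Omega$ be the set of spread tuples, with uniform probability measure $\nu$.

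No spread tuple conflicts with itself. Also $|\Omega_0|/|\Omega|\ge1-\binom t2/t^2\ge1/2$.

**The graph $H$.** Sample $N/q$ independent uniform spread $t$-tuples of edges. For each sample, create a *group* of $q$ vertices, one for each way of turning its edges into atoms. This gives $N$ vertices, labeled $\sigma_1,\dots,\sigma_N\in\Omega_0$. Join $i$ and $j$ when $\sigma_i$ and $\sigma_j$ conflict.

With fair coins, the sampling can be done in polynomial time with statistical error $o(1)$, always producing spread tuples.

**Lemma 4.** If $G_0$ is 3-colorable, then $\chi(H)\le k$, and $H$ has an independent set with exactly one vertex in each group.

*Proof.* For any proper coloring of $G$, the vertices of $H$ whose labels agree with it form an independent set with exactly one vertex in each group.

Fix a proper coloring of $G_0$. Color $G$ by permuting the three colors independently and uniformly in each copy. A given spread tuple agrees with the result exactly when $t$ specified copies receive $t$ specified permutations. This has probability $1/q$, and there are at most $(6t^2)^t$ such specifications.

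Take $k$ independent colorings of this kind. The probability that some specification is missed is at most $(6t^2)^te^{-t^2}<1$. So $k$ independent sets cover $H$. ∎

**Lemma 5.** Let $\mathcal S$ be a family of at most $\exp(q^{10})$ subsets of $\Omega_0$, fixed before the sampling. With probability $1-o(1)$, every $S\in\mathcal S$ satisfies
$$|\{i:\sigma_i\in S\}|\le N\bigl(\nu(S)+q^{-3}\bigr).$$

*Proof.* The fraction of a group with labels in $S$ is a $[0,1]$-valued random variable with mean $\nu(S)$. There are $q^{39}$ independent groups. By Hoeffding's inequality, the bound fails for a given $S$ with probability at most $\exp(-2q^{33})$. Take a union bound. ∎

**Throughout Sections 4–6, $G_0$ is far.**

## 4. A rank lower bound on the full product

We isolate the properties of rank that we use, because Section 6 needs a numerical substitute for it.

Let $S\subseteq\Omega_0$. A function $F$ from pairs of subsets of $S$ to the nonnegative integers is *rank-like* if it has the following properties.

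- **(F1)** $F$ is monotone in each argument.
- **(F2)** If every element of $A_1$ conflicts with every element of $B_2$, then
$$F(A_1\cup A_2,\,B_1\cup B_2)\ge F(A_1,B_1)+F(A_2,B_2).$$
- **(F3)** If $F(\{\sigma\},\{\tau\})=0$ for all distinct $\sigma,\tau\in A$, then $F(A,A)\ge|A|$.

The sets in (F2) need not be disjoint. Suppose a matrix $Y$ indexed by $S$ has nonzero diagonal entries and vanishes on conflicting pairs. Then $F(A,B)=\operatorname{rank}Y[A,B]$ is rank-like.

We will use three consequences of the axioms.

- By (F3), $F(\{\sigma\},\{\sigma\})\ge1$.
- If $\sigma$ and $\tau$ conflict, then $F(\{\sigma\},\{\tau\})=0$. To see this, take $A_1=A_2=\{\sigma\}$ and $B_1=B_2=\{\tau\}$ in (F2).
- If all of $A_i$ conflicts with all of $B_j$ whenever $i<j$, then by induction
$$F\Bigl(\bigcup_iA_i,\bigcup_iB_i\Bigr)\ge\sum_iF(A_i,B_i).\tag{2}$$

**Lemma 6 (main lemma).** Every rank-like function on $S\subseteq\Omega_0$ satisfies $F(S,S)\ge K_0\,\nu(S)$.

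*Proof.* Assume $S\neq\emptyset$, and put
$$\mu=\frac{|S|}{|\Omega|},\qquad h=\frac{F(S,S)}{q\mu}.$$
We construct a strategy that wins the $p$-fold game on $G$ with probability at least $1/(448p^2h^3)$.

For a set $\beta$ of literals, let $S_\beta$ be the set of tuples in $S$ that contain every literal of $\beta$. Write $F[\beta,\gamma]=F(S_\beta,S_\gamma)$. In this notation, atoms and tuples stand for their sets of literals, and $+$ denotes union.

**Step 1: two local inequalities.** Let $z_1,\dots,z_6$ be the atoms on an edge, in any order. They conflict pairwise. Apply (2) to the pair $(S_{\beta+z_1},S_\gamma)$, followed by the pairs $(S_{\beta+z_i},S_{\gamma+z_i})$ for $i=2,\dots,6$. With (F1), this gives
$$F[\beta,\gamma]\ge F[\beta+z_1,\gamma]+\sum_{i=2}^6F[\beta+z_i,\gamma+z_i].\tag{3}$$

Next, let $\ell=(x,a)$ be a literal. Take an edge containing $x$, and let $z_1,\dots,z_4$ be its atoms that do not give $x$ the color $a$. Apply (2) to the four pairs $(S_{\beta+z_i},S_{\gamma+z_i})$, followed by $(S_\beta,S_{\gamma+\ell})$. This gives
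$$F[\beta,\gamma]\ge F[\beta,\gamma+\ell]+\sum_{i=1}^4F[\beta+z_i,\gamma+z_i].\tag{4}$$

**Step 2: averaging.** A *random literal* is obtained by choosing a uniform edge, a uniform endpoint of it, and a uniform color. Define
$$f(s,i,j)=\mathbb E\,F[\alpha+\beta,\ \alpha+\lambda].$$
Here $\alpha$ consists of $s$ uniform atoms, $\beta$ of $i$ uniform atoms, and $\lambda$ of $j$ random literals, all independent.

Average (3) over a uniform atom $z_1$. Average (4) over a uniform edge, endpoint and color. In each sum, every atom occurs with the same probability. Hence
$$f(s,i,j)\ge f(s,i+1,j)+5f(s+1,i,j),\tag{5}$$
$$f(s,i,j)\ge f(s,i,j+1)+4f(s+1,i,j).\tag{6}$$

By (F1), $f(s,1,0)\ge f(s+1,0,0)$. So (5) gives
$$f(s,0,0)\le6^{-s}F(S,S).\tag{7}$$
Since $F[\sigma,\sigma]\ge1$ for $\sigma\in S$, we have $f(t,0,0)\ge\mu$. Therefore $h\ge1$.

Now iterate (5) to depth $6p$ and keep one term. Then iterate (6) to depth $3p$ and keep one term. All terms are nonnegative, so
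$$F(S,S)\ge\binom{6p}{p}5^{5p}f(5p,p,0)\ge\binom{6p}{p}5^{5p}\binom{3p}{p}4^{2p}f(7p,p,p).$$
The number $\binom{6p}{p}5^{5p}$ is the largest of the $6p+1$ terms in the expansion of $(1+5)^{6p}$. It is therefore at least $6^{6p}/(7p)$. Likewise $\binom{3p}{p}2^{2p}\ge3^{3p}/(4p)$, so $\binom{3p}{p}4^{2p}\ge6^{2p}3^p/(4p)$. As $q=6^{8p}$, we conclude that
$$3^pf(7p,p,p)\le28p^2\,\frac{F(S,S)}q=28p^2h\mu.\tag{8}$$

**Step 3: Alice often has an answer.** Let $\alpha$ be a tuple of $7p$ atoms, $\beta$ a tuple of $p$ atoms, and $Q\in E^p$. An *answer to $Q$* is one of the $6^p$ tuples of atoms whose edges are $Q$. Write $\alpha\beta$ for concatenation.

Let $\mathcal E(\alpha,\beta,Q)$ be the event that $\alpha\beta\in S$ and some answer $\gamma$ to $Q$ satisfies
$$\alpha\gamma\in S\qquad\text{and}\qquad F(\{\alpha\beta\},\{\alpha\gamma\})\ge1.\tag{9}$$
Let $\eta$ be its probability when $\alpha,\beta,Q$ are independent and uniform. We claim that
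$$\eta\ge\frac{\mu}{4h}.\tag{10}$$

Put $r=\lceil2h\rceil\ge2$. Choose $\alpha,Q_1,\dots,Q_r$ independently and uniformly. Call a pair $(i,\beta)$ *isolated* if $\beta$ is an answer to $Q_i$, $\alpha\beta\in S$, and $\mathcal E(\alpha,\beta,Q_l)$ fails for all $l\ne i$. By a union bound, the expected number of isolated pairs is at least
$$6^p\bigl(r\mu-r(r-1)\eta\bigr).$$

Any two distinct isolated pairs $(i,\beta)$ and $(l,\beta')$ satisfy $F(\{\alpha\beta\},\{\alpha\beta'\})=0$. For $i\ne l$ this follows from isolation. For $i=l$ it holds because $\beta$ and $\beta'$ conflict. In particular $\alpha\beta\ne\alpha\beta'$.

All these tuples lie in $S_\alpha$. By (F3) and (F1), there are at most $F[\alpha,\alpha]$ isolated pairs. By (7), $\mathbb E\,F[\alpha,\alpha]\le6^ph\mu$. Thus
$$r(r-1)\eta\ge(r-h)\mu\ge r\mu/2.$$
Since $r-1\le2h$, this proves (10).

**Step 4: the strategy.** The provers share a uniform element $\alpha\beta$ of $S$, split as in Step 3.

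On question $Q$, Alice returns an answer $\gamma$ satisfying (9) if one exists. Otherwise she answers arbitrarily.

On question $(x_1,\dots,x_p)$, Bob forms the list
$$\mathcal L=\Bigl\{b\in\{1,2,3\}^p:\ F\bigl[\alpha+\beta,\ \alpha+\{(x_i,b_i):i\le p\}\bigr]\ge1\Bigr\}.$$
He returns a uniform element of $\mathcal L$, or an arbitrary answer if $\mathcal L$ is empty.

This experiment is the uniform one conditioned on the event $\alpha\beta\in S$, which has probability $\mu$. So (10) and (8) give
$$\Pr[\mathcal E]\ge\frac1{4h},\qquad \mathbb E|\mathcal L|\le\frac{3^pf(7p,p,p)}\mu\le28p^2h.$$

When $\mathcal E$ holds, (9) and (F1) show that $\mathcal L$ contains the restriction of Alice's answer to Bob's vertices. By Cauchy–Schwarz, the provers win with probability at least
$$\mathbb E\Bigl[\frac{\mathbf 1_{\mathcal E}}{|\mathcal L|}\Bigr]\ge\frac{\Pr[\mathcal E]^2}{\mathbb E|\mathcal L|}\ge\frac1{448p^2h^3},$$
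where the first ratio is read as 0 outside $\mathcal E$.

Fact B now gives $h\ge2^{\delta p/3}/(8p)$. Since $\mu\ge\nu(S)/2$, we obtain $F(S,S)=q\mu h\ge K_0\nu(S)$. ∎

## 5. From the sample to the product: proof of Theorem 1

**Proposition 7.** Fix a field $\mathbb F$. With probability $1-o(1)$, every matrix over $\mathbb F$ that respects $H$ and has rank $\rho\ge1$ has fewer than $\rho N/K$ nonzero diagonal entries.

*Proof.* The claim is trivial for $\rho>K$, so let $\rho\le K$. Use the standard bilinear form on $\mathbb F^\rho$.

A *system* assigns two subspaces $U_\ell,V_\ell\subseteq\mathbb F^\rho$ to each literal $\ell$. It defines the set
$$S=\Bigl\{\sigma\in\Omega_0:\ \langle u,v\rangle\ne0\text{ for some }u\in\bigcap_{\ell\in\sigma}U_\ell,\ v\in\bigcap_{\ell\in\sigma}V_\ell\Bigr\}.$$

*Few sets arise in this way.* Write $U_\ell=\ker P_\ell$ and $V_\ell=\ker R_\ell$, with $\rho\times\rho$ matrices $P_\ell,R_\ell$. Stack these matrices over the $2t$ literals of $\sigma$ to form $P_\sigma$ and $R_\sigma$.

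Then $\sigma\notin S$ exactly when $\ker P_\sigma\subseteq(\ker R_\sigma)^\perp=\operatorname{im}R_\sigma^T$. We also have
$$\operatorname{rank}(P_\sigma R_\sigma^T)=\operatorname{rank}R_\sigma-\dim(\ker P_\sigma\cap\operatorname{im}R_\sigma^T).$$
Hence $\sigma\notin S$ exactly when $\operatorname{rank}(P_\sigma R_\sigma^T)=\operatorname{rank}P_\sigma+\operatorname{rank}R_\sigma-\rho$.

So $S$ is determined by the zero pattern of the minors of order at most $\rho$ of all the matrices $P_\sigma$, $R_\sigma$ and $P_\sigma R_\sigma^T$. These are at most $3\cdot2^{4t\rho}|\Omega|$ polynomials, of degree at most $2\rho$, in $2L\rho^2\le q^5$ variables.

We have $\rho\le q^2$ and $\log|\Omega|=O(\log^2n)$. So Fact C bounds the number of sets by $\exp(q^8)$ for each $\rho$. Lemma 5 therefore applies to the family of all these sets, over all $\rho\le K$. Assume its conclusion.

*Extending a matrix.* Let $X$ respect $H$ and have rank $\rho$. Write $X_{ij}=\langle u_i,v_j\rangle$ with $u_i,v_j\in\mathbb F^\rho$. Take the system
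$$U_\ell=\operatorname{span}\{u_i:\ell\in\sigma_i\},\qquad V_\ell=\operatorname{span}\{v_j:\ell\in\sigma_j\},$$
and let $S$ be its set. If $X_{ii}\ne0$, then $\sigma_i\in S$. If $\ell$ and $\ell'$ conflict, then $U_\ell\perp V_{\ell'}$, because $X$ respects $H$.

For each $\sigma\in S$, choose vectors $u_\sigma,v_\sigma$ witnessing its membership. The matrix $Y_{\sigma\tau}=\langle u_\sigma,v_\tau\rangle$ has rank at most $\rho$, has nonzero diagonal entries, and vanishes on conflicting pairs. Lemma 6 gives $\nu(S)\le\rho/K_0$.

By Lemma 5 and (1), the number of nonzero diagonal entries of $X$ is at most $N(\rho/K_0+q^{-3})<\rho N/K$. ∎

**Proof of Theorem 1.** Output $(H,k)$. Lemma 4 gives the YES case. In the NO case, Proposition 7 shows that a matrix that respects $H$ and has $N$ nonzero diagonal entries has rank greater than $K=\Gamma k$. ∎

## 6. Allowing errors

We first show that the bound on the full product survives small perturbations.

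**Lemma 8.** Let $1\le\rho\le K$ and $S\subseteq\Omega_0$. Let $Y\in\mathbb R^{S\times S}$ have rank at most $\rho$, and suppose that

- $Y_{\sigma\sigma}\ge q^{-3}$ for all $\sigma$;
- $|Y_{\sigma\tau}|\le q^{-13}$ whenever $\sigma$ and $\tau$ conflict;
- $|Y_{\sigma\tau}|\le\Delta:=q^62^{\Gamma+1}$ for all $\sigma,\tau$.

Then $\nu(S)\le\rho/(2K)$.

*Proof.* Obtain $Y'$ from $Y$ by setting the entries at conflicting pairs to zero. Put $D=2\Gamma\rho\le q^2$ and $\theta=q^{-10}$. Call a minor of $Y'$ of order $j$ *large* if its absolute value is at least $\theta^j$. The empty minor is large.

*No minor of order $j\in(D,2D]$ is large.* Let $Z$ be a $j\times j$ submatrix of $Y'$. It differs from a matrix of rank at most $\rho$ by a matrix of operator norm at most $jq^{-13}\le\theta/2$. So all but $\rho$ of its singular values are at most $\theta/2$. The others are at most $j\Delta$. By (1), $2j\Delta/\theta\le8q^{18}2^\Gamma\le2^{2\Gamma}$. Hence
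$$|\det Z|\le(j\Delta)^\rho(\theta/2)^{j-\rho}=\theta^j2^{-j}(2j\Delta/\theta)^\rho\le\theta^j2^{D-j}<\theta^j.$$

Let $F(A,B)$ be the largest order $j\le D$ of a large minor of $Y'[A,B]$. We check that $F$ is rank-like. Property (F1) is clear.

For (F2), take large minors attaining $F(A_1,B_1)$ and $F(A_2,B_2)$. Concatenate their lists of rows and their lists of columns. The resulting matrix is block triangular, so its determinant is the product of the two minors. This product is nonzero, so no row or column is repeated. We have found a large minor of order at most $2D$. By the claim above, its order is at most $D$. This proves (F2).

For (F3), the hypothesis says that all off-diagonal entries of $Y'[A,A]$ have absolute value less than $\theta$. Consider a principal submatrix of order at most $D+1$. By Gershgorin's theorem, each of its eigenvalues has modulus at least $q^{-3}-D\theta\ge\theta$. So its determinant is large. This forces $|A|\le D$, and then $F(A,A)=|A|$.

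Lemma 6 and (1) now give $\nu(S)\le D/K_0\le\rho/(2K)$. ∎

For $X\in\mathbb R^{N\times N}$, define
$$\operatorname{gain}(X)=N-\sum_i(1-X_{ii})^2-\sum_{i\sim j}X_{ij}^2.$$
The last sum runs over ordered pairs of adjacent vertices of $H$.

**Proposition 9.** With probability $1-o(1)$, every real matrix $X$ with all $|X_{ij}|\le2^\Gamma$ satisfies
$$\operatorname{gain}(X)\le\operatorname{rank}(X)\cdot N/K.$$

*Proof.* Let $\rho=\operatorname{rank}X$. We may assume that $1\le\rho\le K$ and $\operatorname{gain}(X)>0$. Then $\sum_{i\sim j}X_{ij}^2\le N$.

*Rounding.* Put $\Lambda=N2^\Gamma$, which bounds the operator norm of $X$. The singular value decomposition gives $X_{ij}=\langle u_i,v_j\rangle$, with vectors in $\mathbb R^\rho$ of norm at most $\sqrt\Lambda$.

Round every coordinate toward zero to a multiple of $\Lambda^{-3}$, and keep the names $u_i,v_j$. Each inner product changes by at most $2\sqrt{\rho\Lambda}\,\Lambda^{-3}\le1/N$. Therefore
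$$\sum_{i\sim j}\langle u_i,v_j\rangle^2\le4N,\qquad|\langle u_i,v_j\rangle|\le2^{\Gamma+1}\quad\text{for all }i,j.\tag{11}$$

*Ellipsoids in place of subspaces.* Put $\kappa=q^6/N$. For each literal $\ell$, define
$$A_\ell=\sum_{i:\,\ell\in\sigma_i}u_iu_i^T,\qquad B_\ell=\sum_{j:\,\ell\in\sigma_j}v_jv_j^T,$$
$$U_\ell=\{u:uu^T\preceq\kappa A_\ell\},\qquad V_\ell=\{v:vv^T\preceq\kappa B_\ell\}.$$
Let $S$ be the set of $\sigma\in\Omega_0$ for which some $u\in\bigcap_{\ell\in\sigma}U_\ell$ and $v\in\bigcap_{\ell\in\sigma}V_\ell$ satisfy $\langle u,v\rangle\ge q^{-3}$.

The set $S$ is determined by the matrices $A_\ell,B_\ell$. Their entries are multiples of $\Lambda^{-6}$ of absolute value at most $\Lambda^2$. For each $\rho$, there are at most $(3\Lambda^8)^{2L\rho^2}\le\exp(q^6)$ such collections of matrices. So $S$ belongs to a family, fixed before the sampling, to which Lemma 5 applies. Assume the conclusion of that lemma.

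*The set $S$ is small.* For $u\in U_\ell$ and $v\in V_{\ell'}$,
$$\langle u,v\rangle^2=\operatorname{tr}(uu^Tvv^T)\le\kappa^2\operatorname{tr}(A_\ell B_{\ell'})=\kappa^2\sum_{i:\,\ell\in\sigma_i}\ \sum_{j:\,\ell'\in\sigma_j}\langle u_i,v_j\rangle^2.$$
By (11), this is always at most $\kappa^2N^22^{2\Gamma+2}=\Delta^2$. If $\ell$ and $\ell'$ conflict, it is at most $4\kappa^2N=4q^{-28}\le q^{-26}$.

Choose witnesses $u_\sigma,v_\sigma$ for each $\sigma\in S$. Lemma 8 applies to $Y_{\sigma\tau}=\langle u_\sigma,v_\tau\rangle$ and gives $\nu(S)\le\rho/(2K)$.

*Most vectors lie in their ellipsoids.* Suppose $\ell\in\sigma_i$. Then $u_i$ lies in the range of $A_\ell$. So $u_i\in U_\ell$ exactly when $u_i^TA_\ell^+u_i\le\kappa$, where $A_\ell^+$ is the pseudoinverse. Moreover,
$$\sum_{i:\,\ell\in\sigma_i}u_i^TA_\ell^+u_i=\operatorname{rank}A_\ell\le\rho.$$
Hence at most $\rho/\kappa$ of these indices have $u_i\notin U_\ell$. The same holds for the vectors $v_i$.

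Call $i$ *bad* if $u_i\notin U_\ell$ or $v_i\notin V_\ell$ for some $\ell\in\sigma_i$. There are at most $2L\rho/\kappa\le Nq^{-3}$ bad indices.

*Conclusion.* We have $\operatorname{gain}(X)\le\sum_i(2X_{ii}-X_{ii}^2)$. Each term is at most 1. A term with $X_{ii}<2q^{-3}$ is at most $4q^{-3}$. If $X_{ii}\ge2q^{-3}$ and $i$ is not bad, then $\sigma_i\in S$. So Lemma 5 and (1) give
$$\operatorname{gain}(X)\le N\bigl(\nu(S)+q^{-3}\bigr)+Nq^{-3}+4Nq^{-3}\le\rho N/K.\qquad∎$$

## 7. Proof of Theorem 2

### (a) Positive weights

Let $M=I_N$. Set $W_{ij}=1$ if $i=j$ or $i\sim j$, and $W_{ij}=N^{-2}$ otherwise. Then $\|M\|_W^2=N$.

*YES case.* Let $C_1,\dots,C_j$ be the $j$ largest classes of a $k$-coloring of $H$. Put $X=\sum_{l\le j}\mathbf 1_{C_l}\mathbf 1_{C_l}^T$, which has rank at most $j$. Then
$$N-\|M-X\|_W^2\ge\sum_{l\le j}\bigl(|C_l|-N^{-2}|C_l|^2\bigr)\ge\Bigl(1-\frac1N\Bigr)\frac{jN}k.\tag{12}$$

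*NO case.* Let $X$ have rank at most $j$ and satisfy $\|M-X\|_W^2<N$. Its entries have absolute value at most $1+N^{3/2}\le2^\Gamma$. By Proposition 9,
$$N-\|M-X\|_W^2\le\operatorname{gain}(X)\le jN/K.$$
Thus $\varphi_j\le j/(\Gamma k)$.

### (b) Missing data

Here unobserved entries may be arbitrarily large. We handle this by copying rows and columns and counting sign patterns, as in the generalization bounds of Srebro, Alon and Jaakkola [SAJ].

Let $T=N^7$. Let $\Pi\subseteq[T]^2$ be the set obtained from $T^2/N^2=N^{12}$ independent uniform samples. Index rows and columns by $[N]\times[T]$. At position $((i,a),(i',b))$:

- $M$ equals 1 if $i=i'$, and 0 otherwise;
- $W$ equals 1 if $i=i'$, or $i\sim i'$, or $(a,b)\in\Pi$, and 0 otherwise.

Then $\|M\|_W^2=NT^2$. For a matrix $X$ of this shape, let $X^{ab}$ be the $N\times N$ submatrix obtained by fixing $a$ and $b$.

*YES case.* Let every $X^{ab}$ equal the matrix used in (12). The resulting matrix has rank at most $j$. Since $|\Pi|\le T^2/N^2$, the same computation gives $\varphi_j\ge(1-1/N)j/k$.

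*NO case.* We first record a property of $\Pi$. The entries of a $T\times T$ matrix of rank at most $N^3$ are quadratic polynomials in $2TN^3$ variables. By Fact D, such matrices have at most $\exp(O(N^{10}\log N))$ sign patterns. A fixed subset of $[T]^2$ of density at least $1/N$ misses $\Pi$ with probability at most $\exp(-N^{11})$. So the following holds with probability $1-o(1)$:

> (∗) If a real $T\times T$ matrix of rank at most $N^3$ has at least $T^2/N$ positive entries, then it has a positive entry in $\Pi$.

Assume (∗) and the conclusion of Proposition 9. We show that $\varphi_j\le2j/K$. This is trivial for $j>K$.

Suppose that $X$ has rank at most $j\le K$ and $NT^2-\|M-X\|_W^2>2jNT^2/K$. Then
$$\sum_{a,b}\operatorname{gain}(X^{ab})>2jNT^2/K.$$
Put $Z_{ab}=\operatorname{gain}(X^{ab})-jN/K$. Each gain is at most $N$. So the fraction of positive entries of $Z$ exceeds $j/K\ge1/N$.

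For fixed $i,i'$, the $T\times T$ matrix $(X^{ab}_{ii'})_{a,b}$ has rank at most $j$. Its entrywise square has rank at most $j^2$. Hence $\operatorname{rank}Z\le Nj+N^2j^2+1\le N^3$.

By (∗), some $(a,b)\in\Pi$ has $\operatorname{gain}(X^{ab})>jN/K$. Every entry of this $X^{ab}$ has weight 1, and the total squared error is less than $NT^2$. So its entries have absolute value at most $1+T\sqrt N\le2^\Gamma$. This contradicts Proposition 9.

Thus $\varphi_j\le2j/(\Gamma k)\le m^{-c}j/k$. ∎

## 8. Proof of Theorem 3

All three parts use the same two facts.

In the YES case, Lemma 4 gives an independent set with exactly one vertex in each group. Let $z\in\{0,1\}^N$ be its indicator vector.

In the NO case, Proposition 7 gives the following with probability $1-o(1)$:

> (∗∗) A matrix that respects $H$ and has a nonzero diagonal entry in each of the $N/q$ groups has rank greater than $K/q\ge\Gamma$.

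### (a) Affine spaces

Require that $X$ respect $H$ and that its diagonal entries sum to 1 in each group. In the YES case, $zz^T$ is a solution. In the NO case, (∗∗) applies to every solution.

### (b) PSD completion

*An auxiliary system.* Take unknown unit vectors $y_0,y_1,\dots,y_N$. For each group $\{i_1,\dots,i_q\}$, take further unit vectors $s_1,\dots,s_{q-1}$, and put $s_0=-y_0$ and $s_q=y_0$. Require
$$s_a-s_{a-1}=y_{i_a}+y_0\quad(1\le a\le q),\qquad\langle y_i+y_0,\ y_j+y_0\rangle=0\quad(i\sim j).\tag{13}$$

In the YES case there is a solution in $\mathbb R^1$. Take $y_0=1$, $y_i=2z_i-1$ and $s_a=2(z_{i_1}+\dots+z_{i_a})-1$.

In any solution, the vectors $y_i+y_0$ sum to $2y_0\ne0$ over each group, and their Gram matrix respects $H$. So in the NO case, (∗∗) forces the dimension to exceed $\Gamma$.

*A normal form.* Rename the unknown unit vectors $x_1,x_2,\dots$. We claim that (13) is equivalent to a list of equations of the form
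$$\sum_{d=1}^3\epsilon_d\langle x_{i_d},x_{j_d}\rangle=-1,\qquad\epsilon_d\in\{\pm1\}.\tag{14}$$
The orthogonality conditions take this form when expanded. For the linear relations, note that four unit vectors $w_1,\dots,w_4$ sum to zero exactly when $\sum_{l\ne i}\langle w_i,w_l\rangle=-1$ for each $i$.

*The partial Gram matrix.* Introduce three copies $x_i^1,x_i^2,x_i^3$ of each unknown. Prescribe $\langle x_i^d,x_i^d\rangle=1$, and prescribe $\langle x_i^d,x_j^{d'}\rangle=0$ for all $i,j$ and $d\ne d'$.

We can force a fresh vector to equal a signed sum of $r\le3$ vectors from distinct copies. Prescribe its squared norm to be $r$, and its inner product with each of the $r$ vectors to be the corresponding sign. Its squared distance from the signed sum is then $r-2r+r=0$.

Using fresh vectors for all sums, prescribe
$$\langle x_i^1+x_i^d,\ x_j^1-x_j^d\rangle=0\qquad\text{for all }i,j\text{ and }d=2,3.$$
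These entries say that the three copies have the same Gram matrix. Finally, for each equation (14), prescribe
$$\Bigl\langle\sum_d\epsilon_dx_{i_d}^d,\ \sum_dx_{j_d}^d\Bigr\rangle=-1.$$

The resulting partial matrix has dimension $O(N^2)$. A solution of (13) in $\mathbb R^1$ gives a PSD completion of rank at most 3: place copy $d$ on the $d$-th coordinate axis of $\mathbb R^3$. Conversely, a PSD completion of rank $\rho$ is a Gram matrix of vectors in $\mathbb R^\rho$, and its first copy solves (13). This proves (b).

### (c) Graph realization

Every diagonal entry in (b) is prescribed. Take one vertex for each vector, and one more for the origin. Join the origin to each vector $w$, with squared length $\langle w,w\rangle$. For each prescribed off-diagonal entry, join $w$ and $w'$, with squared length
$$\langle w,w\rangle+\langle w',w'\rangle-2\langle w,w'\rangle.$$
All these numbers lie in $\{1,\dots,8\}$. The graph has a realization in $\mathbb R^\rho$ exactly when the partial matrix has a PSD completion of rank at most $\rho$. ∎
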